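\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\bs}{\bar{\sigma}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\title[B\'ezout and Barth theorems]{B\'ezout and Barth theorems for subvarieties of Hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

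\begin{document}
\begin{abstract}
We prove B\'ezout and Barth--Lefschetz theorems in a Hyperk\"ahler manifold of dimension $2n$, with no assumption on normal bundles. Two subvarieties meet whenever their codimensions add up to at most $n$. A submanifold of codimension $c$ has the same holomorphic $p$-forms as the ambient space for $p\le n-2c$, and the same rational cohomology in any fixed degree once $n$ is large compared with $c$. As an application we answer, in small codimension, a question of Amerik--Campana on algebraically coisotropic submanifolds.
\end{abstract}
\maketitle

\section{Introduction}
Two classical theorems govern subvarieties of small codimension in $\PP^n$. By B\'ezout's theorem, two subvarieties meet as soon as their codimensions add up to at most $n$. By Barth's theorem \cite{Barth}, a smooth subvariety $Y\subset\PP^n$ of codimension $c$ satisfies
\begin{equation*}
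    H^i(\PP^n,\QQ)\cong H^i(Y,\QQ)\qquad\text{for } i\le n-2c,
\end{equation*}
whether or not it is a complete intersection.

Much work has gone into finding other ambient spaces with these properties. Such results, and analogues of the connectedness theorem of Fulton--Hansen \cite{FH}, are known for homogeneous spaces, abelian varieties and manifolds of non-negative bisectional curvature, see e.g.\ Sommese \cite{Sommese}, Debarre \cite{Debarre} and Schoen--Wolfson \cite{SW}. The proofs rest on a transitive group action or on positivity of the tangent or normal bundle.

A Hyperk\"ahler manifold $X$ of dimension $2n$ offers neither. It has no vector fields, and a smooth divisor can have negative normal bundle along a covering family of curves. Nevertheless, two theorems of Verbitsky show that \emph{divisors} in $X$ resemble those in $\PP^n$. The map $\operatorname{Sym}^nH^2(X)\to H^{2n}(X)$ is injective \cite{Ver96}, so any $n$ prime divisors meet. Moreover $H^i(X,\oO_X(-D))=0$ for $i<n$ and any effective $D\ne0$ \cite{Ver07}. To our knowledge, the corresponding problems in higher codimension were open for subvarieties that are not complete intersections.

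We show that the analogy with $\PP^n$ persists in higher codimension, for every deformation type. The background is collected in Section~\ref{sec:Facts}. In Section~\ref{sec:Bezout} we show that the $c$-th power of the conjugate symplectic form is $\db$-exact outside any subvariety of codimension $c$. This yields our first result.

\begin{theorem}\label{main1}
Let $X$ be a Hyperk\"ahler manifold of dimension $2n$ and $Y\subset X$ a subvariety.
\begin{enumerate}
    \item[(i)] Every subvariety $Z\subset X$ with $\codim Y+\codim Z\le n$ meets $Y$.
    \item[(ii)] Let $f\colon W\to X$ be a holomorphic map from an irreducible compact complex space. If $4\codim Y+\codim f(W)\le n$, then $f^{-1}(Y)$ is connected.
\end{enumerate}
\end{theorem}

The bound in (i) is optimal. In Section~\ref{sec:Barth} we turn to cohomology. For holomorphic forms we obtain exactly the range of Barth's theorem.

\begin{theorem}\label{main2}
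Let $X$ be a Hyperk\"ahler manifold of dimension $2n$ and $Y\subset X$ a smooth subvariety of codimension $c$. Then restriction gives an isomorphism
\begin{equation*}
    H^0(X,\Omega_X^p)\cong H^0(Y,\Omega_Y^p)\qquad\text{for } p\le n-2c.
\end{equation*}
\end{theorem}

This fails in general for $p=n-2c+1$. In a smaller range we control the whole cohomology.

\begin{theorem}\label{main3}
With $X$ and $Y$ as in Theorem~\ref{main2}, restriction gives an isomorphism
\begin{equation*}
    H^i(X,\QQ)\cong H^i(Y,\QQ)\qquad\text{for } i+2\le\frac{2n+2}{(c+1)(2c+1)}.
\end{equation*}
In particular $\Pic(X)_\QQ\cong\Pic(Y)_\QQ$ if $n\ge4c^2+6c+1$.
\end{theorem}

In Section~\ref{sec:Coisotropic} we apply this to algebraically coisotropic submanifolds. Amerik--Campana \cite{AC17}, extending work of Hwang--Viehweg \cite{HV}, proved that a smooth algebraically coisotropic divisor in a projective Hyperk\"ahler manifold of dimension at least $4$ is uniruled. In \cite[Question 1.4]{AC23} they ask whether, in any codimension, a non-uniruled algebraically coisotropic submanifold has to be Lagrangian. They prove this for submanifolds of general type, and obtain further restrictions when the leaves have good minimal models. We answer the question in each fixed codimension for all large $n$, without any hypothesis on the canonical bundle or on minimal models.

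\begin{theorem}\label{main4}
Let $X$ be a projective Hyperk\"ahler manifold of dimension $2n$ and $Y\subset X$ an algebraically coisotropic submanifold of codimension $c\ge1$. If $n\ge4c^2+6c+1$, then $Y$ is uniruled.
\end{theorem}

We make no claim about their question for smaller $n$, and we do not expect the bounds in Theorems~\ref{main1}(ii), \ref{main3} and \ref{main4} to be optimal. The last section contains an application to symplectic automorphisms and the examples behind the sharpness statements above.

\section{Facts on Hyperk\"ahler manifolds and the symplectic codimension}\label{sec:Facts}
We fix notation and recall the Lefschetz properties of the symplectic form. A \emph{subvariety} is an irreducible closed analytic subset. All statements above are trivial for $Y=X$, so we assume $Y\neq X$ throughout.

\begin{definition}
A \emph{Hyperk\"ahler manifold} is a compact simply connected K\"ahler manifold $X$ whose holomorphic $2$-forms are the multiples of one symplectic form $\sigma$.
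\end{definition}

From now on $X$ is such a manifold, $\dim X=2n$, and $\omega$ is a K\"ahler form. We often omit wedge signs. By Beauville \cite{Beauville},
\begin{equation}\label{eq:ring}
    \bigoplus_qH^{0,q}(X)=\CC[\bs]/(\bs^{n+1}).
\end{equation}
This is the cohomology ring of $\PP^n$. The idea of treating $(0,q)$-forms on $X$ like the de Rham complex of a K\"ahler $n$-fold, with $\bs$ as K\"ahler form, is due to Verbitsky, see \cite{Ver07}.

\begin{lemma}\label{lem:Linear}
Let $s$ be a $2$-form of rank $2k$ on a complex vector space $V$.
\begin{enumerate}
    \item[(i)] Multiplication by $s^j$ is injective on $\bigwedge^pV^\vee$ if $p+j\le k$.
    \item[(ii)] The restriction of $s$ to a subspace of codimension $c$ has rank at least $2(k-c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $V=V_1\oplus V_0$ with $V_0=\ker s$. For $a\le k$ the Lefschetz map $s^{k-a}\colon\bigwedge^aV_1^\vee\to\bigwedge^{2k-a}V_1^\vee$ is bijective. Applying this to each summand $\bigwedge^aV_1^\vee\otimes\bigwedge^{p-a}V_0^\vee$ gives (i). For (ii), note that passing to a hyperplane lowers the rank by at most $2$.
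\end{proof}

The following consequence is the holomorphic hard Lefschetz theorem of Fujiki \cite{Fujiki}, in the form that we need.

\begin{corollary}\label{cor:Fujiki}
\leavevmode
\begin{enumerate}
    \item[(i)] If $p+j\le n$, the maps $\sigma^j\colon H^{p,q}(X)\to H^{p+2j,q}(X)$, $q\ge0$, have left inverses $\lambda$ that commute with multiplication by $\bs$.
    \item[(ii)] If $q+j\le n$, multiplication by $\bs^j$ is injective on $H^{p,q}(X)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Compose $\sigma^{n-p-j}\colon\Omega_X^{p+2j}\to\Omega_X^{2n-p}$ with the inverse of the isomorphism $\sigma^{n-p}\colon\Omega^p_X\to\Omega_X^{2n-p}$. This is an $\oO_X$-linear left inverse of $\sigma^j$, so the induced maps on cohomology commute with the action of $H^2(X,\oO_X)$. Part (ii) follows by conjugation.
\end{proof}

Our proofs measure a subvariety by the rank of $\sigma$ on it, which gives slightly stronger results than those in the introduction.

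\begin{definition}
Let $Y\subset X$ be a subvariety and let $2k$ be the rank of $\sigma|_Y$ at a general point. The \emph{symplectic codimension} of $Y$ is $e(Y)=n-k$.
\end{definition}

By Lemma~\ref{lem:Linear}(ii) and $2k\le\dim Y$ we have
\begin{equation}\label{eq:e}
    e(Y)\le\codim Y\le2e(Y).
\end{equation}
Equality holds on the left precisely when $Y$ is \emph{coisotropic}. It holds on the right for symplectic submanifolds.

Finally, recall that integration over a subvariety satisfies Stokes' theorem. We use this as follows.

\begin{lemma}\label{lem:Stokes}
Let $Z$ be a subvariety of a compact K\"ahler manifold $(M,\omega_M)$, and let $\eta$ be a holomorphic $2k$-form on $M$ that does not restrict to zero on the smooth locus of $Z$. Then
\begin{equation*}
    \int_Z\eta\,\bar\eta\,\omega_M^{\dim Z-2k}>0,
\end{equation*}
and $\bar\eta$ is not $\db$-exact on any neighbourhood of $Z$.
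\end{lemma}
\begin{proof}
The integrand is non-negative, and it is positive where $\eta|_Z\neq0$. If $\bar\eta=\db v$ near $Z$, then for reasons of type the integrand equals $d(\eta\,v\,\omega_M^{\dim Z-2k})$ on $Z$, so the integral would vanish.
\end{proof}

\section{Intersections of subvarieties}\label{sec:Bezout}
On $\PP^n$ the $c$-th power of the hyperplane class vanishes on the complement of any subvariety of codimension $c$. All our results come from the following counterpart in Dolbeault cohomology.

\begin{proposition}\label{prop:Support}
Let $Y\subset X$ be a subvariety, $e=e(Y)$, and $U$ an open neighbourhood of $Y$. Then there is a smooth $\db$-closed $(0,2e)$-form $\tau$ on $X$, with compact support in $U$, such that $\tau-\bs^e$ is $\db$-exact.
\end{proposition}

The fundamental class of $Y$ is of no direct use here, as it has type $(c,c)$ and is not determined by a single degree. We multiply it up to holomorphic degree $2n$ and then divide by the volume form $\sigma^n$.

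\begin{proof}
Put $k=n-e$. Every smooth $(2n,2k)$-form on $X$ is uniquely of the form $\sigma^n\varphi$ with $\varphi$ of type $(0,2k)$. Hence
\begin{equation*}
    \langle T,\sigma^n\varphi\rangle=\int_Y\varphi\,\sigma^k\,\omega^{\dim Y-2k}
\end{equation*}
defines a current $T$ of bidegree $(0,2e)$ supported in $Y$. The right hand side vanishes for $\db$-exact $\varphi$, so $T$ is $\db$-closed. By Lemma~\ref{lem:Stokes} it does not vanish for $\varphi=\bs^k$. Thus the class of $T$ in $H^{0,2e}(X)$ is non-zero, and by \eqref{eq:ring} it is a non-zero multiple of $\bs^e$.

It follows that $\bs^e$ is $\db$-exact on $X\setminus Y$ as a current. Currents and smooth forms compute the same Dolbeault cohomology, so $\bs^e=\db v$ for a smooth form $v$ on $X\setminus Y$. Choose a smooth function $\chi$ that is $0$ near $Y$ and $1$ near $X\setminus U$. Then $\tau=\bs^e-\db(\chi v)$ has the required properties.
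\end{proof}

By \eqref{eq:e}, the next statement contains Theorem~\ref{main1}(i).

\begin{theorem}\label{thm:Bezout}
If $Y,Z\subset X$ are subvarieties with $e(Y)+e(Z)\le n$, then $Y\cap Z\neq\varnothing$.
\end{theorem}
\begin{proof}
Suppose they are disjoint, and put $e=e(Y)$. By Proposition~\ref{prop:Support} for $U=X\setminus Z$, the form $\bs^e$ is $\db$-exact near $Z$. But $e\le n-e(Z)$ means that $\sigma^e|_Z\neq0$, which contradicts Lemma~\ref{lem:Stokes}.
\end{proof}

If the preimage of $Y$ under a map is disconnected, the pullback of $\tau$ splits into two forms with product zero. We rule this out by linear algebra.

\begin{lemma}\label{lem:Idempotent}
Let $s$ be a $2$-form of rank at least $8e$ on $V$, and suppose that $\eta\in\bigwedge^{2e}V^\vee$ satisfies $\eta^2=s^e\eta$. Then $\eta=0$ or $\eta=s^e$.
\end{lemma}
\begin{proof}
A Zariski tangent vector $\xi\in\bigwedge^{2e}V^\vee$ to the scheme of solutions at $\eta$ satisfies $(2\eta-s^e)\xi=0$. Since $(2\eta-s^e)^2=s^{2e}$, we get $s^{2e}\xi=0$, and so $\xi=0$ by Lemma~\ref{lem:Linear}(i). Hence there are only finitely many solutions.

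Write $V=V_1\oplus V_0$ with $V_0=\ker s$. The connected group $\operatorname{Sp}(V_1)\times\CC^*$, with $\CC^*$ scaling $V_0$, preserves $s$. It therefore fixes every solution. Its invariants in $\bigwedge^{2e}V^\vee$ are the multiples of $s^e$, so $\eta=ts^e$. Finally $s^{2e}\neq0$ gives $t^2=t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}(ii)]
Put $c=\codim Y$, $c'=\codim f(W)$ and $e=e(Y)\le c$. After normalization and Stein factorization we may assume that $W$ is normal and $f$ is finite. The set $f^{-1}(Y)$ is non-empty by part (i). It is locally cut out in $W\times Y$ by $2n$ equations, so each irreducible component $D$ has $\codim f(D)\le c+c'$. As $n-c-c'\ge e$, we get
\begin{equation}\label{eq:component}
    \sigma^e|_{f(D)}\neq0.
\end{equation}

Let $\widetilde W\to W$ be a projective resolution and $g\colon\widetilde W\to X$ the composition. Then $\widetilde W$ is projective over $X$, hence K\"ahler. Suppose that $f^{-1}(Y)=D_1\sqcup D_2$ with $D_1,D_2$ closed and non-empty. Since $g$ is proper, $Y$ has a neighbourhood $U$ with $g^{-1}(U)=U_1\sqcup U_2$, where $U_j$ is open and contains the preimage of $D_j$. With $\tau$ as in Proposition~\ref{prop:Support} we have $g^*\tau=\tau_1+\tau_2$, where $\tau_j$ is $\db$-closed with compact support in $U_j$. In particular $\tau_1\tau_2=0$.

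On a compact K\"ahler manifold, every Dolbeault class of type $(0,q)$ contains exactly one conjugate of a holomorphic form. Let $\bar\eta_j$ be this representative for $\tau_j$. Uniqueness gives the equalities of forms
\begin{equation*}
    \eta_1+\eta_2=g^*\sigma^e,\qquad\eta_1\eta_2=0.
\end{equation*}
At a general point $g^*\sigma$ has rank at least $2(n-c')\ge8e$. By Lemma~\ref{lem:Idempotent}, one of $\eta_1,\eta_2$ vanishes at each such point. As $\widetilde W$ is irreducible, one of them vanishes identically, say $\eta_1$. Then $\tau_1$ is $\db$-exact, and so $g^*\bs^e$ is $\db$-exact on $U_1$. But $U_1$ contains a subvariety of $\widetilde W$ mapping onto a component of $D_1$. This contradicts \eqref{eq:component} and Lemma~\ref{lem:Stokes}.
\end{proof}

\section{Cohomology of subvarieties}\label{sec:Barth}
Throughout this section $Y\subset X$ is a subvariety of codimension $c$ and $e=e(Y)\ge1$. We first show that the kernel and cokernel of restriction are killed by a power of $\bs$. Afterwards we cancel this power by hard Lefschetz, following the pattern of Hartshorne's proof of Barth's theorem \cite{Hartshorne}.

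\begin{proposition}\label{prop:Torsion}
Let $p,q\ge0$ and $N=e(p+1)$.
\begin{enumerate}
    \item[(i)] If $x\in H^{p,q}(X)$ restricts to zero in $H^{p+q}(Y,\CC)$, then $\bs^Nx=0$.
    \item[(ii)] If $Y$ is smooth and $a\in H^{p,q}(Y)$, then $\bs^Na=b|_Y$ for some $b\in H^{p,q+2N}(X)$.
\end{enumerate}
\end{proposition}

We would like to extend $a$ to a neighbourhood $U$ of $Y$ and multiply it by $\tau$. This works for Dolbeault classes on $U$.

\begin{lemma}\label{lem:Dolbeault}
Let $U$ be an open neighbourhood of $Y$. For every $p$, the kernel and the cokernel of $H^*(X,\Omega^p_X)\to H^*(U,\Omega^p_U)$ are killed by $\bs^e$.
\end{lemma}
\begin{proof}
Take $\tau$ as in Proposition~\ref{prop:Support}. Multiplying by $\tau$ and extending by zero gives a map $\Phi\colon H^q(U,\Omega_U^p)\to H^{q+2e}(X,\Omega_X^p)$. Since $\tau-\bs^e$ is $\db$-exact, we have $\Phi(x|_U)=\bs^ex$ and $\Phi(a)|_U=\bs^ea$.
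\end{proof}

However, a class on $Y$ extends to $U$ only as a de Rham class, and there is no Hodge decomposition on $U$. We therefore remove the components of low holomorphic degree one at a time. Write $F^r$ for the space of smooth forms whose components all have holomorphic degree at least $r$.

\begin{lemma}\label{lem:Filtration}
Let $U$ be an open neighbourhood of $Y$ and $y$ a smooth form on $U$ with $dy\in F^r$. Then there are a closed form $b$ on $X$ and a form $z$ on $U$ such that
\begin{equation*}
    \bs^{er}y-b|_U-dz\in F^r.
\end{equation*}
\end{lemma}
\begin{proof}
For $0\le j\le r$ we construct $y_j\in F^j$ of the form $\bs^{ej}y-b_j|_U-dz_j$, with $b_j$ closed on $X$. We start with $y_0=y$.

Let $j<r$, and let $w$ be the component of $y_j$ of holomorphic degree $j$. As $dy_j=\bs^{ej}dy$ lies in $F^{j+1}$, we have $\db w=0$. By Lemma~\ref{lem:Dolbeault} we can write
\begin{equation*}
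    \bs^ew=b'|_U+\db z'
\end{equation*}
with forms $b'$ on $X$ and $z'$ on $U$ of holomorphic degree $j$. We may take $b'$ harmonic, hence closed. Then $y_{j+1}=\bs^ey_j-b'|_U-dz'$ lies in $F^{j+1}$. It has the required form because $\bs$ is closed.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Torsion}]
Choose an open neighbourhood $U$ that deformation retracts onto $Y$.

For (i), represent $x$ by a closed $(p,q)$-form. Then $x|_U=dy$ for some form $y$. Lemma~\ref{lem:Filtration} with $r=p$ gives $y'\in F^p$ with $dy'=\bs^{ep}x|_U$. Taking the components of holomorphic degree $p$, we see that $\bs^{ep}x|_U$ is $\db$-exact. Now Lemma~\ref{lem:Dolbeault} gives $\bs^{e(p+1)}x=0$.

For (ii), choose a closed form $y$ on $U$ whose restriction to $Y$ represents $a$. Lemma~\ref{lem:Filtration} with $r=p+1$ gives $b\in H^*(X,\CC)$ such that $\bs^Na-b|_Y$ lies in the step $F^{p+1}H^*(Y,\CC)$ of the Hodge filtration. It remains to replace $b$ by its component of type $(p,q+2N)$.
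\end{proof}

Part (i) and Corollary~\ref{cor:Fujiki}(ii) give an injectivity theorem, which also holds for singular $Y$.

\begin{corollary}\label{cor:Injective}
The restriction $H^{p,q}(X)\to H^{p+q}(Y,\CC)$ is injective if $q+e(p+1)\le n$.\qed
\end{corollary}

We now prove Theorem~\ref{main2}, with $e$ in place of $c$.

\begin{theorem}\label{thm:Forms}
If $Y$ is smooth, then $H^0(X,\Omega^p_X)\to H^0(Y,\Omega^p_Y)$ is bijective for $p\le n-2e$.
\end{theorem}
\begin{proof}
Injectivity is the conjugate of Corollary~\ref{cor:Injective} for type $(0,p)$. Let $a$ be a holomorphic $p$-form on $Y$. Proposition~\ref{prop:Torsion}(ii), applied to $\bar a\in H^{0,p}(Y)$, shows that $\sigma^ea$ is the restriction of a holomorphic $(p+2e)$-form on $X$. By \eqref{eq:ring} this form equals $\sigma^ex$ for some $x\in H^0(X,\Omega^p_X)$. Thus $\sigma^e(a-x|_Y)=0$ as a form on $Y$. At a general point $\sigma|_Y$ has rank $2(n-e)$, and $p+e\le n-e$. Hence $a=x|_Y$ by Lemma~\ref{lem:Linear}(i).
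\end{proof}

For other Hodge types, two steps of this proof break down. The class $b$ from Proposition~\ref{prop:Torsion} is no longer automatically divisible by $\bs^N$. Moreover $\bs^N$ can no longer be cancelled pointwise on $Y$. We handle the second problem by pushing products forward to $X$.

\begin{lemma}\label{lem:Cancel}
Let $Y$ be smooth and $p+q+c+N\le n$. Then multiplication by $\bs^N$ is injective on $H^{p,q}(Y)$.
\end{lemma}
\begin{proof}
Put $i=p+q$ and let $\iota\colon Y\to X$ be the inclusion. Suppose $\bs^Na=0$. For any $a'\in H^{q,p}(Y)$, the class $\iota_*(aa')\in H^{i+c,i+c}(X)$ is killed by $\bs^N$, by the projection formula. It therefore vanishes by Corollary~\ref{cor:Fujiki}(ii). Since $i\le\dim Y$, we obtain
\begin{equation*}
    \int_Ya\,a'\,\omega^{\dim Y-i}=\int_X\iota_*(aa')\,\omega^{\dim Y-i}=0.
\end{equation*}
By the hard Lefschetz theorem on $Y$, this pairing between $H^{p,q}(Y)$ and $H^{q,p}(Y)$ is perfect. So $a=0$.
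\end{proof}

For the first problem we extend $a$ twice, once with $\bs$ and once with $\sigma$, and compare the results. The following theorem implies Theorem~\ref{main3}. The claim there on Picard groups follows from the cases $i=1,2$ and the Lefschetz theorem on $(1,1)$-classes.

\begin{theorem}\label{thm:Barth}
If $Y$ is smooth and $(i+2)(e+1)(2e+1)\le2n+2$, then $H^i(X,\QQ)\to H^i(Y,\QQ)$ is bijective.
\end{theorem}
\begin{proof}
It suffices to treat $H^{p,q}$ for $p+q=i$, and by conjugation we may assume $q\le p$. We claim that
\begin{equation}\label{eq:range}
    q+3e(p+1)+2e^2(q+1)\le n.
\end{equation}
Indeed, for fixed $i$ the left hand side is an affine function of $q$ with slope $(2e-1)(e-1)\ge0$. Its value at $q=i/2$ is $(\frac i2+1)(e+1)(2e+1)-1$, which is at most $n$. In particular, Corollary~\ref{cor:Injective} gives injectivity.

Now let $a\in H^{p,q}(Y)$, and put $N=e(p+1)$ and $M=e(q+1)$. By Proposition~\ref{prop:Torsion}(ii) and its conjugate, there are classes $b\in H^{p,q+2N}(X)$ and $b'\in H^{p+2M,q}(X)$ with
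\begin{equation*}
    \bs^Na=b|_Y,\qquad\sigma^Ma=b'|_Y.
\end{equation*}
The class $\sigma^Mb-\bs^Nb'$ has type $(p+2M,q+2N)$ and restricts to zero on $Y$. For this type, the hypothesis of Corollary~\ref{cor:Injective} reads $q+2N+e(p+2M+1)\le n$, which is exactly \eqref{eq:range}. Hence $\sigma^Mb=\bs^Nb'$ on $X$.

By \eqref{eq:range} we also have $p+M\le n$. Let $\lambda$ be the left inverse of $\sigma^M$ from Corollary~\ref{cor:Fujiki}(i), and put $x=\lambda(b')\in H^{p,q}(X)$. Then
\begin{equation*}
    b=\lambda(\sigma^Mb)=\lambda(\bs^Nb')=\bs^Nx,
\end{equation*}
and therefore $\bs^N(a-x|_Y)=0$. Finally, $c\le2e$ gives $p+c\le2e(p+1)$, so that $p+q+c+N\le q+3e(p+1)\le n$. By Lemma~\ref{lem:Cancel} we conclude $a=x|_Y$.
\end{proof}

\begin{question*}
Does Theorem~\ref{main3} hold for all $i\le n-2c$? Is a smooth subvariety with $2c<n$ simply connected?
\end{question*}

\section{Algebraically coisotropic submanifolds}\label{sec:Coisotropic}
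In this section $X$ is projective and $Y\subset X$ is a smooth coisotropic subvariety of codimension $c$, with $0<c<n$. Put $m=n-c$. The kernel of $\sigma|_Y$ is a regular foliation of rank $c$, and $Y$ is \emph{algebraically coisotropic} if its leaves are algebraic. In this case the leaves are the fibres of a morphism $f\colon Y\to B$ onto a normal projective variety of dimension $2m$. Over a dense open subset of $B$ we have $\sigma|_Y=f^*\eta$ for a symplectic form $\eta$, see \cite[Section 2]{AC23}.

The strategy is to extend an ample class of $B$ to $X$ by Theorem~\ref{main3}. Up to sign, the extension turns out to be big on $X$ but not on $Y$. This produces rational curves through every point of $Y$, and coisotropy keeps them inside $Y$.

We write $q_X$ for the Beauville--Bogomolov--Fujiki form. On real $(1,1)$-classes it is a positive multiple of $\alpha\mapsto\int_X\alpha^2(\sigma\bs)^{n-1}$. We need two known results.

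\begin{theorem}[{Huybrechts \cite{Huybrechts}, see also \cite[Section 4]{Boucksom}}]\label{thm:Big}
If $\alpha\in\Pic(X)_\QQ$ satisfies $q_X(\alpha)>0$, then $\alpha$ or $-\alpha$ is big.
\end{theorem}

\begin{theorem}[{Takayama \cite{Takayama}, see also \cite{BBP}}]\label{thm:Takayama}
Let $L$ be a big divisor on a smooth projective variety with trivial canonical bundle. Then every irreducible component of the augmented base locus $\mathbf{B}_+(L)$ is uniruled.
\end{theorem}

\begin{lemma}\label{lem:Square}
Let $Y$ be algebraically coisotropic and $A$ very ample on $B$. If $\alpha\in\Pic(X)_\QQ$ restricts to the class of $f^*A$, then $q_X(\alpha)>0$.
\end{lemma}
\begin{proof}
Let $\omega_B$ be the Fubini--Study form of the embedding given by $A$. By the $\partial\db$-lemma on $Y$, and since smooth functions extend from $Y$ to $X$, we can represent $\alpha$ by a closed real $(1,1)$-form with $\alpha|_Y=f^*\omega_B$. There is a unique $(0,2)$-form $\beta$ on $X$ with
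\begin{equation}\label{eq:onX}
    n\,\alpha^2\sigma^{n-1}=\beta\,\sigma^n,
\end{equation}
and it is $\db$-closed. We claim that on $Y$
\begin{equation}\label{eq:onY}
    m\,\alpha^2\sigma^{m-1}=\beta\,\sigma^m.
\end{equation}

At a point of $Y$, choose a basis $x_1,y_1,\ldots,x_n,y_n$ of the cotangent space of $X$ such that $\sigma=\sum x_j\wedge y_j$ and $T_Y=\{y_{m+1}=\dots=y_n=0\}$. The leaf is then tangent to the dual vectors of $x_{m+1},\ldots,x_n$. For covectors $a=\sum(s_jx_j+t_jy_j)$ and $a'=\sum(s'_jx_j+t'_jy_j)$, put
\begin{equation*}
    \{a,a'\}=\sum_{j=1}^n(s_jt'_j-t_js'_j).
\end{equation*}
Then $n\,aa'\sigma^{n-1}=\{a,a'\}\sigma^n$. If $a$ and $a'$ vanish on the leaf, then $s_j=s'_j=0$ for $j>m$, and so also $m\,aa'\sigma^{m-1}=\{a,a'\}\sigma^m$ on $T_Y$.

Write $\alpha=\sum_\theta a_\theta\wedge\bar\theta$, where $\theta$ runs through our basis. Then
\begin{equation*}
    \alpha^2=-\sum_{\theta,\theta'}a_\theta\,a_{\theta'}\,\bar\theta\,\bar\theta',\qquad
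    \beta=-\sum_{\theta,\theta'}\{a_\theta,a_{\theta'}\}\,\bar\theta\,\bar\theta'.
\end{equation*}
The terms involving $\bar y_{m+1},\ldots,\bar y_n$ vanish on $T_Y$. For all other $\theta$, the covector $a_\theta$ vanishes on the leaf because $\alpha|_Y=f^*\omega_B$. This proves \eqref{eq:onY}.

By \eqref{eq:ring}, the form $\beta-t\bs$ is $\db$-exact for some $t\in\CC$. Hence \eqref{eq:onY} and \eqref{eq:onX} give
\begin{align*}
    m\int_Y\alpha^2(\sigma\bs)^{m-1}\omega^c&=t\int_Y(\sigma\bs)^m\omega^c,\\
    n\int_X\alpha^2(\sigma\bs)^{n-1}&=t\int_X(\sigma\bs)^n.
\end{align*}
Both integrals on the right are positive. So is the first integral on the left, since $\omega_B^2(\eta\bar\eta)^{m-1}$ is a positive volume form on a dense open subset of $B$ and $\omega^c$ is one on the leaves. Thus $t>0$, and the second equation gives $q_X(\alpha)>0$.
\end{proof}

\begin{lemma}\label{lem:Curves}
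If every point of the coisotropic subvariety $Y$ lies on a rational curve of $X$, then $Y$ is uniruled.
\end{lemma}
\begin{proof}
The scheme $\Hom(\PP^1,X)$ has countably many components. Hence there is a smooth irreducible variety $T$ and a family of non-constant maps $\ev\colon\PP^1\times T\to X$ such that $\ev_0=\ev|_{\{0\}\times T}$ maps $T$ dominantly to $Y$. Let $E\supset Y$ be the closure of the image of $\ev$.

Every holomorphic $2$-form on $\PP^1\times T$ is pulled back from $T$. Thus $\ev^*\sigma$ is the pullback of $\ev_0^*\sigma$, and the two forms have the same generic rank. Dominant morphisms are generically submersive, so $e(E)=e(Y)=c$. By \eqref{eq:e} we get $\codim E\ge c$. As $E$ is irreducible, $E=Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main4}]
Let $A$ be very ample on $B$. By Theorem~\ref{main3}, the class of $f^*A$ is the restriction of some $\alpha\in\Pic(X)_\QQ$. By Lemma~\ref{lem:Square} and Theorem~\ref{thm:Big}, there is a big divisor $L$ on $X$ whose class is a non-zero multiple of $\alpha$.

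The divisor $L$ is numerically trivial on the fibres of $f$, which have dimension $c\ge1$. So $L|_Y$ is not big, and therefore $Y\subset\mathbf{B}_+(L)$. By Theorem~\ref{thm:Takayama}, $Y$ is contained in a uniruled subvariety of $X$. Every point of a uniruled projective variety lies on a rational curve \cite[IV.1]{Kollar}, so Lemma~\ref{lem:Curves} applies.
\end{proof}

\section{Fixed loci, examples and numerics}\label{sec:Examples}
\subsection*{Symplectic submanifolds}
A symplectic submanifold $F\subset X$ has $e(F)=n-\frac12\dim F$. Here Theorems~\ref{thm:Bezout} and \ref{thm:Forms} already give information around the middle dimension.

\begin{corollary}
Two disjoint symplectic submanifolds $F,F'\subset X$ satisfy $\dim F+\dim F'\le2n-2$. A symplectic submanifold with $\dim F>n$ has $b_1(F)=0$.\qed
\end{corollary}

The components of the fixed locus of a finite group of symplectic automorphisms are disjoint symplectic submanifolds. Hence at most one of them has dimension $\ge n$.

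\subsection*{Lagrangian fibrations}
An elliptic K3 surface $S\to\PP^1$ induces a fibration with connected fibres
\begin{equation*}
    \pi\colon X=S^{[n]}\to\operatorname{Sym}^n\PP^1=\PP^n.
\end{equation*}
Let $V\subset\PP^n$ be a general translate of a smooth subvariety of codimension $c$. By Kleiman's transversality theorem, $Y=\pi^{-1}(V)$ is a smooth subvariety of codimension $c$. Holomorphic forms on $V$ pull back injectively to $Y$.

\begin{example}
Two general linear subspaces whose codimensions add up to $n+1$ have disjoint preimages. So Theorem~\ref{main1}(i) is sharp for every pair of codimensions.
\end{example}

\begin{example}
Let $n\ge2$ and let $V$ be a hypersurface of degree $n+2$. Then $h^{n-1,0}(Y)\ge n+1$, whereas $h^{n-1,0}(X)\le1$.

Next let $n=2c$, and let $V\subset\PP^{2c}$ be the scroll given by a stable bundle of rank $c$ and degree $2c+1$ on an elliptic curve. Then $h^{1,0}(Y)\neq0$. In both cases Theorem~\ref{main2} fails for $p=n-2c+1$.
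\end{example}

\subsection*{Generalized Kummer varieties}
The factor $p+1$ that we lost in Lemma~\ref{lem:Filtration} cannot simply be dropped.

\begin{example}
Let $A$ be an abelian surface and $k\ge2$. Let $X\subset A^{[2k]}$ be the generalized Kummer variety, so that $n=2k-1$. The subschemes $\{\pm a_1,\ldots,\pm a_k\}$ are dense in a component $Y$ of the fixed locus of $-1$. This component is symplectic and birational to the Hilbert scheme of $k$ points on the Kummer surface of $A$. By \cite{Huybrechts} the two are deformation equivalent.

By \cite{GS} we have $b_3(Y)=0$ and $b_3(X)=8$. Since $h^{3,0}(X)=0$, the space $H^{1,2}(X)$ is non-zero, and it restricts to zero on $Y$. Here $e(Y)=k-1$, and for $(p,q)=(1,2)$ we find $q+e(p+1)=n+1$. So the bound in Corollary~\ref{cor:Injective} is sharp.
\end{example}

\subsection*{Low codimension}
The following table lists, for a smooth subvariety $Y$ of codimension $c$, the least $n$ for which our theorems give the stated conclusion.
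\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|cccc}
$c$ & 2 & 3 & 4 & 5\\ \hline
$b_1(Y)=0$ & 5 & 7 & 9 & 11\\
$h^{2,0}(Y)=1$ & 6 & 8 & 10 & 12\\
connected preimage in every irreducible finite cover & 8 & 12 & 16 & 20\\
$\Pic(X)_\QQ\cong\Pic(Y)_\QQ$ & 29 & 55 & 89 & 131
\end{tabular}
\end{center}

\end{document}
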